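\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\pr}{\mathbb P}
\newcommand{\cc}{\leftrightarrow}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\bx}{{\boldsymbol\xi}}
\newcommand{\by}{{\boldsymbol\eta}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Corrections to mass scaling to all orders\\ for the near-critical 2D Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
In a magnetic field $h>0$, truncated correlations of the critical square lattice Ising model decay along an axis at an exponential rate $m(h)$, which is known to be of order $h^{8/15}$. We prove that $m(h)$ has a complete asymptotic expansion as $h\downarrow0$, with the exponents predicted by the renormalization group. It begins
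\[
m(h)=c_0h^{8/15}+c_1h^{8/5}+c_2h^2+O\big(h^{38/15}|\log h|^C\big).
\]
The proof combines disagreement percolation on a cylinder, an exact formula for matrix elements of local operators at zero field, and a unitary renormalization of the transfer matrix.
\end{abstract}

\section{Introduction}

Onsager's solution of the square lattice Ising model \cite{Ons} does not extend to a non-zero magnetic field, and the critical model in a small field has to be studied by other means. Let $\langle\cdot\rangle_h$ be the state on $\Z^2$ with weights $\exp(\beta\sum_{x\sim y}\sigma_x\sigma_y+h\sum_x\sigma_x)$, where $\beta=\beta_c=\frac12\log(1+\sqrt2)$ and $h>0$. Write $\langle\sigma_x;\sigma_y\rangle_h$ for the covariance of two spins. The \emph{mass} is
\[
m(h)=-\lim_{t\to\infty}t^{-1}\log\langle\sigma_0;\sigma_{(t,0)}\rangle_h .
\]
Camia, Jiang and Newman \cite{CJN} proved the following theorem. Klausen and Raoufi \cite{KR} gave a random current proof of the decay estimate, and a third proof appears in \cite{JK1}.

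\begin{theorem}[\cite{CJN,KR}]\label{known}
There are $B_0,C_0\in(0,\infty)$ such that, for $0<h\le1$ and $x\ne0$,
\[
0\le\langle\sigma_0;\sigma_x\rangle_h\le C_0|x|^{-1/4}e^{-B_0h^{8/15}|x|},\qquad B_0h^{8/15}\le m(h)\le C_0h^{8/15}.
\]
\end{theorem}

For fixed $h$, Ott \cite{Ott} proved Ornstein--Zernike asymptotics. Jiang and Klausen \cite{JK2} recently showed that the lowest mass of the continuum field is isolated, and Panis \cite{Pan} studied mass scaling in dimensions $d\ge4$. These results do not describe $m(h)$ beyond its order of magnitude. We determine its asymptotic form to every order. Let
\[
\cE=\big\{2i+\tfrac{11}4j+\tfrac{15}4k:\ i,j,k\in\N_0\big\}=\big\{0,2,\tfrac{11}4,\tfrac{15}4,4,\tfrac{19}4,\tfrac{11}2,\dots\big\}.
\]

\begin{theorem}\label{main}
There are real polynomials $P_\alpha$, $\alpha\in\cE$, such that for every $p\in(0,\infty)\setminus\cE$, as $h\downarrow0$,
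\[
m(h)=h^{8/15}\Big(\sum_{\alpha\in\cE,\ \alpha<p}h^{8\alpha/15}P_\alpha(\log h)+O(h^{8p/15})\Big).
\]
The polynomials $P_0,P_2,P_{11/4}$ are constants $c_0,c_1,c_2$, and $c_0>0$. In particular, for some $C$,
\[
m(h)=c_0h^{8/15}+c_1h^{8/5}+c_2h^2+O\big(h^{38/15}|\log h|^C\big).
\]
\end{theorem}

The proof first replaces the plane by a cylinder whose circumference exceeds the correlation length by a logarithmic factor. There we remove the terms of the transfer matrix that change the zero-field energy by a large amount. What remains depends on the circumference in an explicit way, which yields an approximate linear recurrence for the mass under a change of scale. The three generators of $\cE$ come from the lattice corrections to the free theory, from an even local operator generated at order $h^2$, and from an odd one generated at order $h^3$.

We note what the theorem says about the decay estimate. Let $\langle\cdot\rangle_{a,h}$ be the critical model on $a\Z^2$ with field $ha^{15/8}\le1$.

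\begin{corollary}
For distinct $x,y\in a\Z^2$,
\[
\langle\sigma_x;\sigma_y\rangle_{a,h}\le Ca^{1/4}\min\{|x-y|,h^{-8/15}\}^{-1/4}e^{-m_{a,h}\|x-y\|_\infty},
\]
where $m_{a,h}$ is the exact rate of decay along the axes. For fixed $h$ and $a\downarrow0$,
\[
m_{a,h}=c_0h^{8/15}+c_1h^{8/5}a^2+c_2h^2a^{11/4}+O\big(a^{15/4}|\log a|^C\big).
\]
\end{corollary}

\begin{proof}
By reflection positivity, $\langle\sigma_0;\sigma_{(t,y)}\rangle_h=\int\lambda^{|t|}e^{iy\theta}d\varrho(\lambda,\theta)$ for a positive measure $\varrho$ supported in $0\le\lambda\le e^{-m(h)}$. Hence, for integers $0\le s\le\|x\|_\infty$,
\begin{equation}\label{RP}
\langle\sigma_0;\sigma_x\rangle_h\le\langle\sigma_0;\sigma_{(s,0)}\rangle_h\,e^{-m(h)(\|x\|_\infty-s)}.
\end{equation}
Take $s=\min\{\|x\|_\infty,\lceil h^{-8/15}\rceil\}$, use Theorem \ref{known} and rescale. Then apply Theorem \ref{main} to $m_{a,h}=a^{-1}m(ha^{15/8})$.
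\end{proof}

Expansions of this kind are predicted by the theory of corrections to scaling of Wegner \cite{Weg} and Aharony and Fisher \cite{AF}. For the present model, Caselle and Hasenbusch \cite{CH} derived the first terms heuristically and fitted them to transfer matrix data. Zamolodchikov's $E_8$ theory \cite{Zam} and Fateev's formula \cite{Fat} predict $c_0=4.0103\ldots$, see \cite{CH}. We do not use integrability in a field, and we do not evaluate the coefficients. In particular we do not decide which $P_\alpha$ with $\alpha>0$ vanish, or whether logarithms really occur. Nor do we treat decay rates in directions other than the axes.

\section{Preliminaries}

Throughout, $0<h\le1$, distances are in the supremum norm, and $B_k(z)$ is the box of radius $k$ around $z$. The positive constants $c,C$ may change from line to line.

\emph{Column $t$} of the cylinder $\Z\times\Z_N$ is $\{t\}\times\Z_N$. Let $X_j,Y_j,Z_j$, $0\le j<N$, be Pauli matrices, with $Z_j$ the spin. Put $\mathsf A=\sum Z_jZ_{j+1}$, $\mathsf B=\sum X_j$ and $M_0=\sum Z_j$. Since $\beta$ is self-dual, the transfer matrix is a multiple of
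\[
T(h)=e^{hM_0/2}e^{\beta\mathsf A/2}e^{\beta\mathsf B}e^{\beta\mathsf A/2}e^{hM_0/2}.
\]
Let $\lambda_0>\lambda_1\ge\lambda_2$ be its largest eigenvalues on rotation invariant vectors, and set $m_N(h)=\log(\lambda_0/\lambda_1)$.

\subsubsection*{Disagreement percolation}

We use the representation of Chayes, Machta and Redner \cite{CMR}; see also \cite{AHP,DHX,JK2}. Let $\sigma,\sigma'$ be independent Ising configurations, possibly with different boundary spins. Open each edge $uv$ with $\sigma_u=\sigma_v=-\sigma'_u=-\sigma'_v$ independently with probability $1-e^{-4\beta}$, and let $\pr$ be the joint law. An open edge is \emph{positive} if $\sigma_u=1$. Being positive is increasing in $(\sigma,-\sigma')$ and the independent edge variables, so positive edges satisfy the FKG inequality.

Exchanging $\sigma$ and $\sigma'$ on an open cluster preserves the weight of a configuration. This has two consequences \cite[Lemmas 2.1 and 2.2]{JK2}. For equal boundary conditions,
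\begin{equation}\label{cov}
\langle\sigma_x;\sigma_y\rangle=2\,\pr(x\cc y).
\end{equation}
If $Z^{\xi\eta}$ is the partition function with spins $\xi$ on a set $A$ and $\eta$ on a disjoint set $B$, then
\begin{equation}\label{swap}
Z^{\xi\eta}Z^{\xi'\eta'}\,\pr^{\xi\eta,\xi'\eta'}(A\not\cc B)=Z^{\xi\eta'}Z^{\xi'\eta}\,\pr^{\xi\eta',\xi'\eta}(A\not\cc B).
\end{equation}
Suppose that $\pr(A\not\cc B)\ge\theta$ for all boundary spins. By \eqref{swap}, all cross-ratios $Z^{\xi\eta}Z^{\xi'\eta'}/(Z^{\xi\eta'}Z^{\xi'\eta})$ lie in $[\theta,1/\theta]$. So changing the spins on $B$ changes the conditional law on $A$ by a factor of at most $1/\theta$.

\begin{lemma}[{\cite[Proposition 2.4 with its proof, Remark 3, Lemma 2.7]{JK2}}]\label{JK}
Let $k\ge3$.
\begin{itemize}
\item[(a)] For any spins outside $B_{2k}$, with probability at least $c$ a circuit of plus spins in $B_{2k}\setminus B_k$ surrounds $B_k$. Changing the spins outside $B_{2k}$ changes the $\pr$-probability of an event in $B_k$ by a factor of at most $C$.
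\item[(b)] For any spins outside $B_{8k}$, with probability at least $c\exp(-Ch^2k^{15/4})$ an open circuit in $B_{4k}\setminus B_k$ surrounds $B_k$.
\end{itemize}
\end{lemma}

The circuit in (b) may be required to be positive. This holds by symmetry for equal boundary conditions, and then in general by (a).

\begin{lemma}\label{cyl}
On the cylinder, the following bounds hold for all boundary spins.
\begin{itemize}
\item[(a)] If $4k+3\le N$ and the spins outside $B_{2k}(z)$ are fixed, then $\pr(z\cc\partial B_k(z))\le Cke^{-m(h)k}$.
\item[(b)] If the spins are fixed on sets $A,B$ at distance at least $r\in[20,N]$, then $\pr(A\cc B)\le C|A|r^3e^{-m(h)r/5}$.
\item[(c)] If they are fixed on columns $A,B$ at distance $w\in[20,N]$, then $\pr(A\not\cc B)\ge e^{-CN/w}$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), compare with the plane using Lemma \ref{JK}(a), and apply \eqref{cov} and \eqref{RP} with $s=0$. For (b), apply (a) with $k=\lfloor r/5\rfloor$ to each vertex at distance $\lfloor r/2\rfloor$ from $A$. For (c), cover the middle column by at most $CN/w$ boxes of radius $\lfloor w/5\rfloor$. By FKG, with probability at least $e^{-CN/w}$ each box is surrounded by a plus circuit in each copy. This blocks all open paths, because an open path consists of minus spins in one of the copies.
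\end{proof}

\subsubsection*{Free fermions}

We recall the zero-field solution \cite{SML} in a convenient form. Let
\[
\gamma_{2j}=X_0\cdots X_{j-1}Z_j,\qquad\gamma_{2j+1}=-X_0\cdots X_{j-1}Y_j,\qquad\gamma(\zeta)=\sum_{x=0}^{2N-1}\zeta^x\gamma_x .
\]
Let $\Pi=\prod X_j$. An operator is \emph{even} if it commutes with $\Pi$, and \emph{odd} if it anticommutes with $\Pi$. In the sector $\Pi=\pm1$ we set $\gamma_{x+2N}=\mp\gamma_x$ and use the modes $\zeta^{2N}=\mp1$. Then $X_j=-i\gamma_{2j}\gamma_{2j+1}$ and $Z_jZ_{j+1}=-i\gamma_{2j+1}\gamma_{2j+2}$ for all $j$. Hence $\gamma_x\gamma_{x+n}$ is a product of Pauli matrices on at most $n+2$ consecutive sites, given by the same expression for all $N$ and both sectors.

Take a mode $\zeta=e^{i\theta}$. On the span of the even-$x$ and odd-$x$ parts of $\gamma(\zeta)$, with Pauli matrices $\mathsf p_1,\mathsf p_2,\mathsf p_3$, we have $\ad\mathsf A=2(\sin\theta\,\mathsf p_1-\cos\theta\,\mathsf p_2)$ and $\ad\mathsf B=2(\sin\theta\,\mathsf p_1+\cos\theta\,\mathsf p_2)$. Since $\sinh2\beta=1$, conjugation by $T(0)$ acts there as
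\[
2-\cos2\theta+2\sin\theta\big[(\cos^2\theta+\sqrt2\sin^2\theta)\mathsf p_1+(1-\sqrt2)\sin\theta\cos\theta\,\mathsf p_2\big]=e^{\varepsilon(\theta)(\cos\vartheta\,\mathsf p_1+\sin\vartheta\,\mathsf p_2)}.
\]
Here $\varepsilon(\theta)=2\operatorname{arsinh}(\sin\theta)$, and $\vartheta=\vartheta(\theta)\in(-\frac\pi2,\frac\pi2)$ is odd, $\pi$-periodic and real analytic. Write $\varepsilon=\sum_{n\ge1}\varepsilon_n\sin n\theta$ and $\vartheta=\sum_{n\ge1}\vartheta_n\sin2n\theta$, and define
\[
H=\frac i4\sum_{x=0}^{2N-1}\sum_{n\ge1}\varepsilon_n\gamma_x\gamma_{x+n},\qquad R=-\frac18\sum_{x=0}^{2N-1}\sum_{n\ge1}\vartheta_n(-1)^x\gamma_x\gamma_{x+2n}.
\]
These are rotation invariant spin interactions with exponentially decaying coefficients. They satisfy $\ad H=-\varepsilon\,\mathsf p_1$ and $\ad R=-\frac i2\vartheta\,\mathsf p_3$. Therefore $T(0)=e^Re^{-H}e^{-R}$: for either sign convention, both sides are positive, have determinant one and act in the same way on the $\gamma_x$. Thus $T(h)$ is unitarily equivalent to
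\begin{equation}\label{T}
e^{hM/2}e^{-H}e^{hM/2},\qquad M=e^{-R}M_0e^R .
\end{equation}

Let $\Omega$ and $\Omega_-$ be the unit vectors in the sectors $\Pi=1$ and $\Pi=-1$ that are annihilated by all modes of their sector with $\operatorname{Im}\zeta>0$. They are the Perron--Frobenius vectors of $\mathsf A+\mathsf B$ in the two sectors, so they are rotation invariant. Put $\Omega'=(2N)^{-1/2}\gamma(1)\Omega_-$, and choose the phases so that $v_N=\langle\Omega,\Omega'\rangle\ge0$. From now on we add a constant to $H$ so that $H\Omega=0$, and we define $d_N$ by $H\Omega_-=d_N\Omega_-$.

\begin{lemma}\label{vac}
We have $v_N>0$. Both $Nd_N$ and $N^{1/8}v_N$ have asymptotic expansions in non-negative powers of $N^{-2}$, with positive constant terms.
\end{lemma}

\begin{proof}
We use Boole's formula, the alternating form of Euler--Maclaurin summation. If $f$ is smooth on $[0,1]$ and vanishes at both ends, then $\sum_{l=1}^{2N-1}(-1)^lf(l/2N)$ has an expansion in odd powers of $1/N$ that starts with $(f'(1)-f'(0))/(8N)$. This applies to $d_N=-\frac12\sum_l(-1)^l\varepsilon(\pi l/2N)$ and gives $Nd_N\to\pi/4$.

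The squared modulus of the overlap of two Fock vacua is the modulus of the determinant of scalar products between orthonormal bases of their annihilators \cite{BB}. The annihilators of $\Omega'$ and $\Omega_-$ differ only in the sign in $\gamma(1)\pm i\gamma(-1)$, and $\langle\Omega,\Omega_-\rangle=0$. By linearity in this one column,
\[
v_N^2=\sqrt2\,\Big|\det\Big(\frac{1/N}{1-e^{i\pi(j'-j-1/2)/N}}\Big)_{j,j'=0}^{N-1}\Big|=\sqrt2\,N^{-N}\prod_{l=1}^{2N-1}\Big(2\sin\frac{\pi l}{4N}\Big)^{(-1)^l(2N-l)},
\]
where the second equality is Cauchy's determinant formula. Write $2\sin\frac{\pi l}{4N}=\frac{\pi l}{2N}e^{\rho(l/2N)}$ with $\rho$ smooth. Then
\[
\log v_N^2=\tfrac12\log2+N\log\tfrac2\pi+\sum_l(-1)^l(2N-l)\log l+\sum_l(-1)^l(2N-l)\rho(l/2N).
\]
The last sum has an expansion in $N^{-2}$. By the formulas of Boole and Wallis, the first sum is $N\log\frac\pi2-\frac14\log N$ plus such an expansion.
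\end{proof}

We now fix an orthonormal eigenbasis of $H$. The \emph{creators} of a sector are the operators $(4N)^{-1/2}\gamma(\zeta)$ with $\operatorname{Im}\zeta<0$, together with $(2N)^{-1/2}\gamma(1)$ in the sector $\Pi=-1$. Label a creator by $k\in[0,N/2]$, writing $\zeta=e^{-i\pi k/N}$ (a right mover) or $\zeta=-e^{i\pi k/N}$ (a left mover). Order the labels independently of $N$. The basis consists of the ordered products of an even number of creators applied to $\Omega$, and of an odd number of creators of the other sector applied to $\Omega'$.

The \emph{level} of a basis vector is $\sum k$. Its energy is $\sum\varepsilon(\pi k/N)$, plus $d_N$ if $\Pi=-1$. So for large $N$,
\begin{equation}\label{level}
\text{level}\le NH\le C(\text{level}+1).
\end{equation}
A basis vector of level below $N/2$ is rotation invariant exactly when right and left movers contribute equally to its level. For $E<N/2$, let $\cF_E$ be the span of the invariant basis vectors of level at most $E$. The labels identify the spaces $\cF_E$ for different $N$. We write $O|_E$ for the compression of an operator $O$ to $\cF_E$. If $\tau_j$ is rotation by $j$ sites, then $(\sum_j\tau_jO)|_E=N\,O|_E$.

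Finally, let $\Theta$ be complex conjugation in the spin basis followed by the reflection $j\mapsto N-1-j$. It maps $\gamma_x\gamma_y$ to $\gamma_{2N-1-x}\gamma_{2N-1-y}$, as one checks first for $y=x+1$. So it commutes with $R$, $M$, $\Pi$ and the occupation numbers $\gamma(\bar\zeta)\gamma(\zeta)$. In particular it maps each basis vector to a multiple of itself.

\section{Main result}

We deduce Theorem \ref{main} from three propositions, which are proved in the following sections. The first passes from the plane to the cylinder. Its part (a) is a weak but uniform version of the finite-size estimate predicted by L\"uscher \cite{Lus}.

\begin{proposition}\label{P1}
Suppose that $L=Nh^{8/15}\ge(\log N)^{11/10}$. Uniformly in such $h$, for large $N$:
\begin{itemize}
\item[(a)] $m_N(h)=m(h)+O(N^{-p})$ for every $p$;
\item[(b)] $N\log(\lambda_1/\lambda_2)\ge\exp(-CL^{4/5})$.
\end{itemize}
\end{proposition}

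The second says that at low energy a local operator depends analytically on $1/N$.

\begin{proposition}\label{P2}
Let $E,\ell\ge1$, and let $O$ be an even or odd operator on the sites $0,\dots,\ell-1$. There is a holomorphic function $F$ from the disc $|t|<c/(E\ell^2)$ to the operators on $\cF_E$ such that, whenever $1/N$ lies in the disc:
\begin{itemize}
\item[(a)] if $O$ is even, then $O|_E=F(1/N)$, $\|F\|\le C\|O\|$, and $F(0)$ is a scalar;
\item[(b)] if $O$ is odd, then $O|_E=v_NF(1/N)$ and $\|F\|\le C(E\ell^2)^{1/4}\|O\|$. If moreover $O=O^*$ and $\sum_j\tau_jO$ commutes with $\Theta$ for all large $N$, then $F(-t)=F(t)$.
\end{itemize}
\end{proposition}

The third is proved from the first two. Fix $b\in\{2,3\}$. A polynomial is \emph{admissible} if it is a product of factors $z-b^{-\alpha}$ with $\alpha\in\cE$, in which each of $\alpha=0,2,\frac{11}4$ occurs at most once.

\begin{proposition}\label{P3}
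For every $p$ there is an admissible polynomial $\sum_jq_jz^j$ such that, with $N_j=b^j\nu$,
\[
\sum_jq_j\,N_j\,m_{N_j}\big((L/N_j)^{15/8}\big)=O(\nu^{-p})
\]
as the integer $\nu$ tends to infinity, uniformly in $\frac12(\log\nu)^{6/5}\le L\le2(\log\nu)^{6/5}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mu(x)=x\,m(x^{-15/8})$. This function is continuous, since $m_N\to m$ locally uniformly by Proposition \ref{P1}(a). Fix a positive $p\notin\cE$. For large $x$, take $\nu=\lceil x(\log x)^{6/5}\rceil$ and $L=\nu/x$. Then $N_j/L=b^jx$, so Propositions \ref{P1}(a) and \ref{P3} give
\begin{equation}\label{rec}
\sum_jq_j\,\mu(b^jx)=O(x^{-p}).
\end{equation}

Call a finite sum $\sum_{\alpha<p,\,r\ge0}c_{\alpha,r}(x)x^{-\alpha}\log^rx$ a \emph{$b$-sum} if its coefficients are continuous and invariant under $x\mapsto bx$. Suppose that $f$ is continuous and that $f(bx)-b^{-\alpha}f(x)$ is a $b$-sum up to $O(x^{-p})$. We claim that so is $f$. The $b$-sum can be inverted exactly within $b$-sums, and this raises the degree in $\log x$ only at the exponent $\alpha$, by one. So we may assume that $f(bx)-b^{-\alpha}f(x)=O(x^{-p})$. If $\alpha>p$, iteration gives $f=O(x^{-p})$. If $\alpha<p$, then $(b^jx)^\alpha f(b^jx)$ converges locally uniformly to some $c(x)$, and $f(x)=c(x)x^{-\alpha}+O(x^{-p})$. This proves the claim.

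Apply the claim to the factors of the polynomial in \eqref{rec}, one at a time. Up to $O(x^{-p})$, the function $\mu$ is a $b$-sum in which $r$ is less than the multiplicity of the root $b^{-\alpha}$. This holds for both $b=2$ and $b=3$.

Let $c$ and $c'$ be the coefficients of the largest monomial $x^{-\alpha}\log^rx$ in the $2$-sum and the $3$-sum. Then $c-c'\to0$ at infinity. Evaluating at $2^ix$, where $i,j\to\infty$ and $2^i3^{-j}\to1$, gives $c(x)=c'(x)$. This continuous function is invariant under the dense group $\{2^i3^j:i,j\in\Z\}$, so it is constant. Subtracting this term and repeating, we find that all coefficients are constant. By uniqueness of asymptotic expansions they do not depend on $p$. Finally, $c_0\ge B_0$ by Theorem \ref{known}.
\end{proof}

\section{Proof of Proposition \ref{P1}}

In this section $\log N=o(L)$, so polynomial factors in $N$ are $e^{o(L)}$. By Theorem \ref{known}, $m(h)\ge B_0L/N$.

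\begin{proof}[Proof of (a)]
Let $r=\lfloor NL^{-1/20}\rfloor$. Then $r=o(N)$ and $m(h)r/\log N\to\infty$. By Lemma \ref{cyl}(b) and \eqref{swap},
\begin{equation}\tag{MIX}
\pr(\mathcal A_1\cap\mathcal A_2)\le2\,\pr(\mathcal A_1)\pr(\mathcal A_2)
\end{equation}
for events depending on sets of polynomial size at distance at least $r$. By the Markov property, the same holds for two half-cylinders at distance $r$.

\emph{Step 1: crossing probabilities.} Let $q(t)$ be the probability that columns $0$ and $t$ are connected. By \eqref{cov} and the spectral theorem applied to the sum of the spins in a column, $q(t)\le N^2e^{-m_Nt}$.

Conversely, the columns $\xi_t$ of $\sigma$ form a reversible Markov chain, which has a normalized eigenfunction $f$ with eigenvalue $e^{-m_N}$. Then $2e^{-m_Nt}=\mathbb E[(f(\xi_0)-f(\xi_0'))(f(\xi_t)-f(\xi_t'))]$. By exchanging the copies on the clusters that meet column $t$, we see that only configurations with a connection contribute. So $q$ decays exactly at rate $m_N$. By (MIX), $q(k(t+r))\le(2q(t))^k$, and letting $k\to\infty$ gives
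\begin{equation}\label{q}
\tfrac12e^{-m_N(t+r)}\le q(t)\le N^2e^{-m_Nt}.
\end{equation}
Lemma \ref{cyl}(a) gives $q(t)\le CN^2e^{-m(h)t}$ for $t=\lfloor N/5\rfloor$. Hence $m_N\ge(1-o(1))m(h)$.

Next, place overlapping boxes of radius $\lceil h^{-8/15}\rceil$ along the axis and require a positive circuit around each. The outermost of these circuits form a connected set. So FKG and Lemma \ref{JK}(b) give $m_N\le CL/N$. Therefore, uniformly in $t\ge0$,
\begin{equation}\label{q2}
q(t)=e^{-m_Nt+o(L)},\qquad cL\le Nm_N\le CL .
\end{equation}
Finally, FKG and \eqref{cov} show that $e^{-m_Nt}$ is at least $\frac14\langle\sigma_0;\sigma_{(t,0)}\rangle$, computed on the cylinder. For fixed $h$ and $t$, this covariance converges to its value in the plane. Hence $\limsup_Nm_N\le m(h)$, and so $m_N\to m(h)$ for fixed $h$.

\emph{Step 2: long clusters are thin.} Fix an integer $p\ge1$ and let $t=N^{p+1}$. Let $\mathcal C$ be the cluster of the origin, and let $\mathcal A$ be the event that it reaches column $t$. Then $\pr(\mathcal A)\ge q(t)/N$. By \eqref{q2}, the probability that $\mathcal C$ leaves the columns $[-2t,2t]$ is $o(\pr(\mathcal A))$.

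Call vertices $z,z'$ a \emph{wide pair} if their columns differ by at most $3r$ and their distance along $\Z_N$ is at least $N/10$. We claim that for each wide pair
\begin{equation}\label{wide}
\pr(\mathcal A;\ z,z'\in\mathcal C)\le e^{-m_Nt-cL}.
\end{equation}
Let $w=\lfloor\kappa N\rfloor$ for a small constant $\kappa<1/50$, and let $\Sigma$ consist of the columns within $2w$ of $z$. Let $d\le4w$ be the length of $\Sigma\cap[0,t]$. The part of $[0,t]$ at distance at least $r$ from $\Sigma$ consists of at most two intervals, and both are crossed. By (MIX) and \eqref{q2}, they contribute a factor $e^{-m_N(t-d)+o(L)}$. It remains to extract a factor $e^{-m_Nd-cL}$ from events inside $\Sigma$.

Both $z\cc\partial B_w(z)$ and $z'\cc\partial B_w(z')$ occur, and each has probability at most $e^{-c\kappa L}$. This suffices if $d=0$. Otherwise an open path crosses $\Sigma\cap[0,t]$ inside these columns, starting from one of $N$ vertices $y$. There are two cases.
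\begin{itemize}
\item The path reaches distance $\lfloor N/50\rfloor$ from $y$. This has probability at most $e^{-cL}$ with $c$ independent of $\kappa$. For small $\kappa$, this is at most $e^{-m_Nd-cL/2}$.
\item The path stays in $B_{N/50}(y)$. This box is at distance at least $r$ from $B_w(z)$ or from $B_w(z')$. So (MIX) gives the bound $2q(d)e^{-c\kappa L}$.
\end{itemize}
This proves \eqref{wide}. There are polynomially many pairs in the columns $[-2t,2t]$. Hence, with probability at least $\frac12\pr(\mathcal A)$, the cluster reaches column $t$, stays in $[-2t,2t]$ and contains no wide pair.

\emph{Step 3: changing the circumference.} Let $\Gamma$ be such a value of $\mathcal C$, and let $N'\in[N/2,2N]$ be an integer. The part of $\Gamma$ in any $3r+1$ consecutive columns lies over an arc shorter than $N/10$. So $\Gamma$ lifts to $\Z^2$, column by column from the origin, and the lift projects to a set $\Gamma'\subset\Z\times\Z_{N'}$. Since $r=o(N)$, both projections are graph isomorphisms on the $r$-neighbourhood of the lift. In particular $\Gamma\mapsto\Gamma'$ is injective.

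By Lemma \ref{cyl}(b), the probabilities of $\mathcal C=\Gamma$ and $\mathcal C=\Gamma'$ on the two cylinders are both within a factor $1+o(1)$ of the probability computed in this neighbourhood with plus boundary spins. Summing over $\Gamma$ and using \eqref{q} and \eqref{q2}, we get
\[
N'^2e^{-m_{N'}t}\ge e^{-m_Nt-o(L)}.
\]
Since $L\le N$, it follows that $m_{N'}\le m_N+N^{-p}$. Applying this to both $N$ and $2N$ gives $|m_{2N}-m_N|\le N^{-p}$. Now sum along $N,2N,4N,\dots$ and use the convergence from Step 1.
\end{proof}

\begin{proof}[Proof of (b)]
Let $\mathsf P$ be the transition matrix of the column chain, let $\pi$ be its stationary law, and put $k_s(\xi,\eta)=\mathsf P^s(\xi,\eta)/\pi(\eta)$. Set $w=\lfloor NL^{-4/5}\rfloor$ and $t=2N+w$. The kernel $k_s$ has the same cross-ratios as the partition function of a slab of length $s$, and it has $\pi$-mean one in each variable. So Lemma \ref{cyl}(b,c) gives
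\begin{equation}\label{k}
k_w\le e^{CL^{4/5}},\qquad|k_s-1|\le e^{-cL}\quad(s\ge N).
\end{equation}

By a \emph{pair} we mean $\bx=(\xi,\xi')$ with $\xi\ge\xi'$ and $\xi\ne\xi'$. Put $\nabla_\bx f=f(\xi)-f(\xi')$. Let $u(\bx)>0$ be the probability that columns $0$ and $N$ are connected when the two chains start from $\xi$ and $\xi'$. Exchanging the copies on clusters gives
\begin{equation}\label{osc}
|\nabla_\bx\mathsf P^Nf|\le u(\bx)(\max f-\min f).
\end{equation}

Let $p(\bx,\by)$ be the probability that columns $0$ and $t$ are connected, given the pairs $\bx$ and $\by=(\eta,\eta')$ on these columns. If $\eta$ and $\eta'$ are interchanged, no connection is possible, since clusters have constant sign. So \eqref{swap} gives
\begin{align*}
k_t(\xi,\eta)k_t(\xi',\eta')\,p(\bx,\by)&=k_t(\xi,\eta)k_t(\xi',\eta')-k_t(\xi,\eta')k_t(\xi',\eta)\\
&=k_t(\xi',\eta')\,\nabla_\bx\nabla_\by k_t-\nabla_\bx k_t(\cdot,\eta')\,\nabla_\by k_t(\xi',\cdot).
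\end{align*}
Applying \eqref{osc} to $k_{t-N}$ and using \eqref{k}, we obtain
\begin{equation}\label{grad}
\nabla_\bx\nabla_\by k_t=(1+o(1))\,p(\bx,\by)+O(e^{-cL})\,u(\bx)u(\by).
\end{equation}

In each copy, the joint law of the columns $[0,N]$ and $[N+w,t]$ has density $k_w/k_t$ with respect to two independent chains started from the ends. Hence $p(\bx,\by)\le e^{CL^{4/5}}u(\bx)u(\by)$.

For a lower bound, note that each of these two blocks alone has density $1+o(1)$. So column $N$ contains an arc of length at most $w$ that is reached from column $0$ with conditional probability at least $cu(\bx)w/N$. The same holds for column $N+w$, reached from column $t$, with $u(\by)$. These connections are positive. For at least $w$ of the $N$ rotations of $\by$, the two arcs lie in one box of radius $2w$, and a positive circuit around this box joins the connections. Since $h^2w^{15/4}\le L^{3/4}$, FKG and Lemma \ref{JK}(b) give $p(\bx,\by)\ge e^{-CL^{3/4}}u(\bx)u(\by)$ for these rotations.

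Let $g_\bx$ be the average over rotations of the function $\eta\mapsto\nabla_\bx k_t(\cdot,\eta)/u(\bx)$. By \eqref{grad} and the two bounds, there is $K=e^{CL^{4/5}}$ such that
\[
K^{-1}u(\by)\le\nabla_\by g_\bx\le Ku(\by)\qquad\text{for all pairs }\bx,\by .
\]
So $K^2g_{\bx_1}-g_{\bx_2}$ is increasing, and it has mean zero. For rotation invariant $f$ we have $\nabla_\bx\mathsf P^tf=u(\bx)\,\pi(g_\bx f)$. If $f$ is also increasing, FKG for $\pi$ gives
\[
\nabla_{\bx_2}\mathsf P^tf/u(\bx_2)\le K^2\,\nabla_{\bx_1}\mathsf P^tf/u(\bx_1).
\]

Consider the cone of increasing rotation invariant functions modulo constants. It is closed, pointed and has non-empty interior. We have shown that $\mathsf P^t$ maps it to a subset of diameter at most $4\log K$ in Hilbert's projective metric. By the Birkhoff--Hopf theorem \cite{EN}, the ratio of the second eigenvalue to the first is at most the hyperbolic tangent of a quarter of the diameter. Thus $(\lambda_2/\lambda_1)^t\le\tanh\log K\le1-K^{-2}$.
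\end{proof}

\section{Proof of Proposition \ref{P2}}

Write $t=1/N$. The operators on the sites $0,\dots,\ell-1$ are spanned by the ordered monomials $\gamma_S$, $S\subset\{0,\dots,2\ell-1\}$. We use these to identify them with an exterior algebra. Contraction with $\gamma_x$ and exterior multiplication by $\gamma_x$ are the maps
\[
\iota_xO=\tfrac12(\gamma_xO-\Pi O\Pi\gamma_x),\qquad\wedge_xO=\tfrac12(\gamma_xO+\Pi O\Pi\gamma_x).
\]
Neither increases the operator norm.

Let $\mathcal Z_-=\{\zeta:\zeta^{2N}=-1,\ \operatorname{Im}\zeta<0\}$ and $\mathcal Z_+=\{\zeta:\zeta^{2N}=1,\ \operatorname{Im}\zeta>0\}$. Define
\[
D(z)=\prod_{\zeta\in\mathcal Z_-\cup\mathcal Z_+}(1-z/\zeta),\qquad s(z,z')=\frac{z-z'}{1-zz'} .
\]
The polynomial $D$ has degree $2N-1$ and leading coefficient $-i$, and $D(-\bar z)=\overline{D(z)}$. Summing geometric series gives
\begin{equation}\label{logD}
\log D(z)=-\tfrac12\log(1-z^2)-i\sum_{n<2N,\ n\text{ odd}}\tan\Big(\frac{\pi nt}4\Big)\frac{z^n}n+O(z^{2N}).
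\end{equation}
Put $\tilde D(\kappa)=N^{-1/2}e^{i\pi\kappa t/2}D(e^{i\pi\kappa t})$. Evaluating the product at two points, and telescoping it, we find
\begin{equation}\label{legs}
\tilde D(0)=\sqrt2e^{-i\pi/4},\quad\tilde D(\tfrac12)=\frac{\sqrt2e^{i\pi/4}}{\cos(\pi t/4)},\quad
\frac{\tilde D(\kappa+1)}{\tilde D(\kappa)}=\frac{\sin(\frac{\pi t}2\kappa)\,\cos(\frac{\pi t}2(\kappa+\frac12))}{\sin(\frac{\pi t}2(\kappa+\frac12))\,\cos(\frac{\pi t}2(\kappa+1))}.
\end{equation}

\begin{lemma}\label{kernel}
As polynomials in $z$ and $z'$,
\[
v_N^{-1}\langle\Omega,\gamma(z)\gamma(z')\Omega'\rangle=\frac{(1+z^{2N})(1-z'^{2N})}{1-zz'}-iD(z)D(z')s(z,z').
\]
Consequently $\gamma(-1)\Omega'=-i\gamma(1)\Omega'$.
\end{lemma}

\begin{proof}
The left side has degree at most $2N-1$ in each variable. It vanishes if $z\in\mathcal Z_-$ or $z'\in\mathcal Z_+$, and its symmetric part is $\sum_{x<2N}(zz')^x$. The right side is a polynomial, because $(z-z^{-1})D(z)D(z^{-1})=-i(z^{2N}-z^{-2N})$, and it has the same three properties. The difference is antisymmetric, so it is divisible by $D(z)D(z')$. By its degree it is a constant multiple of this symmetric polynomial, and hence zero.

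The vectors $\gamma(\pm1)\Omega'$ are both multiples of $\Omega_-$. Taking $z'=\pm1$ and using $D(-1)=iD(1)$ gives their ratio.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P2}(a)]
Fix a sector, and let $\varpi_t$ be the expectation in its vacuum $\Omega$ or $\Omega'$. For $n=y-x>0$, summing over the modes shows that $K_t(x,y)=\varpi_t(\gamma_x\gamma_y)$ vanishes if $n$ is even. If $n$ is odd, it equals
\[
\frac{it}{\sin(\pi nt/2)}\qquad\text{or}\qquad it\cot(\pi nt/2)+i(-1)^xt
\]
in the two sectors. These functions are holomorphic in the disc and have the same value $K_0$ at $t=0$. Also $|K_t-K_0|\le C|t|$. By Wick's theorem,
\[
\varpi_t=\varpi_0\circ\exp\sum_{x<y}(K_t-K_0)(x,y)\,\iota_y\iota_x .
\]
Here $\varpi_0$ is a limit of states, so it has norm one. Thus $\varpi_t$ extends holomorphically, with norm at most $e^{C\ell^2|t|}\le C$.

Split each $\gamma_x$ into its creating and annihilating parts. Normal ordering gives
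\[
O=\sum_{|S|\text{ even}}\pm\varpi_t(\iota_SO)\,{:}\gamma_S{:}\ ,\qquad\iota_S=\prod_{x\in S}\iota_x .
\]
In the compression of ${:}\gamma_S{:}$, only the $O(E)$ modes with $k\le E$ contribute. Each part of $\gamma_x$ is then $t^{1/2}$ times a combination of orthonormal creation or annihilation operators. The coefficients are $\pm e^{\pm i\pi xkt}$, and a constant for the zero mode by Lemma \ref{kernel}. Hence ${:}\gamma_S{:}|_E$ is holomorphic in $t$, with norm at most $(C\sqrt{E|t|})^{|S|}$. Summing over $S$,
\[
\|F(t)\|\le C\|O\|\big(1+C\sqrt{E|t|}\big)^{2\ell}\le C\|O\| .
\]
In both sectors $F(0)=\varpi_0(O)$.
\end{proof}

For (b) we use a product formula. For the spin operator itself, such formulas go back to Bugrij and Lisovyy \cite{BL}; see \cite{IL} for a proof and \cite{Liu} for the critical chain. We need a version for all local operators, with bounds in operator norm. Leading-order asymptotics of local observables in planar domains were obtained in \cite{GHP}.

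\begin{proof}[Proof of Proposition \ref{P2}(b)]
By taking adjoints, it suffices to consider $\langle\phi,O\psi\rangle$ for basis vectors $\phi,\psi\in\cF_E$ with $\Pi\phi=\phi$ and $\Pi\psi=-\psi$. Let $\zeta_1,\dots,\zeta_r$ list the complex conjugates of the modes of $\phi$, followed by the modes of $\psi$. Write $\zeta_j=\varsigma_je^{i\pi\kappa_jt}$, where $\varsigma_j=\pm1$ and $|\kappa_j|$ is the label of the mode. By rotation invariance $\sum\kappa_j=0$. So $\prod\zeta_j$ is a sign that does not depend on $N$.

\emph{Step 1: the formula.} Let $S=\{x_1<\dots<x_q\}$ with $q$ odd. By Wick's theorem for two non-orthogonal vacua \cite{BB}, $v_N^{-1}\langle\phi,\gamma_S\psi\rangle$ is a Pfaffian. Its entries are obtained from Lemma \ref{kernel} by evaluating at the $\zeta_j$ or by extracting the coefficient of $w^{x_a}$. The first term in the lemma never contributes. Indeed, it vanishes if the left argument comes from $\phi$ or the right argument comes from $\psi$, and its coefficient of $z^xz'^y$ vanishes for $x<y<2N$.

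We now use Schur's identity in the form $\operatorname{Pf}(s(z_i,z_j))=\prod_{i<j}s(z_i,z_j)$, see \cite{Ste}, together with $s(\zeta,w)=\zeta\frac{1-w/\zeta}{1-\zeta w}$. The signs that arise are the same for all odd $q$, and we obtain
\begin{equation}\label{product}
\langle\phi,O\psi\rangle=v_N\,\mathcal V_{\phi\psi}\,\Phi(D_{\phi\psi};O).
\end{equation}
Here $\Phi$ is linear in $O$ and, with constants $c_{\phi\psi}\ne0$ independent of $N$,
\begin{gather*}
\mathcal V_{\phi\psi}=c_{\phi\psi}\prod_j\frac{D(\zeta_j)}{\sqrt N}\prod_{i<j}s(\zeta_i,\zeta_j),\qquad
D_{\phi\psi}(w)=D(w)\prod_j\frac{1-w/\zeta_j}{1-\zeta_jw},\\
\Phi(f;\gamma_S)=(-i)^{(q-1)/2}\,[w_1^{x_1}\cdots w_q^{x_q}]\ \prod_af(w_a)\prod_{a<a'}s(w_a,w_{a'}).
\end{gather*}
In particular $v_N\mathcal V_{\phi\psi}=\langle\phi,\gamma_0\psi\rangle$.

For a matrix $\Xi$, let $\|\Xi\|_{\rm S}$ be the norm of entrywise multiplication by $\Xi$, as a map on operators. This norm is submultiplicative for entrywise products. It is at most $\sup|f|\sup|g|$ if $\Xi_{\phi\psi}=f(\phi)g(\psi)$. Let $N_0$ be the least integer with $1/N_0$ in the disc. By Lemma \ref{vac}, $v_{N_0}^{-1}\le C(E\ell^2)^{1/8}$.

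\emph{Step 2: the factor $\mathcal V$.} Up to a fixed sign, $s(\zeta_i,\zeta_j)$ equals
\[
\frac{\sin(\frac{\pi t}2(\kappa_i-\kappa_j))}{\sin(\frac{\pi t}2(\kappa_i+\kappa_j))}\quad\text{if }\varsigma_i=\varsigma_j,\qquad
\frac{\cos(\frac{\pi t}2(\kappa_i-\kappa_j))}{\cos(\frac{\pi t}2(\kappa_i+\kappa_j))}\quad\text{otherwise}.
\]
Each of these is its value at $t=0$ times $\exp\sum_{n,n'\ge1}\varphi_{nn'}(t\kappa_i)^n(t\kappa_j)^{n'}$. The coefficients depend only on $\varsigma_i\varsigma_j$ and satisfy $|\varphi_{nn'}|\le C^{n+n'}$. Sum the exponents over all pairs. The pairs within one state give a function of that state bounded by $C(E|t|)^2$. The mixed pairs give a series of products of a power sum of $\phi$ and a power sum of $\psi$, where the $n$-th power sum is at most $E^n$ in modulus. So the total has $\|\cdot\|_{\rm S}\le C(E|t|)^2$.

Since $\sum\kappa_j=0$, we may replace $D(\zeta_j)/\sqrt N$ by $\tilde D(\kappa_j)$ if $\varsigma_j=1$, and by $\overline{\tilde D(-\kappa_j)}$ if $\varsigma_j=-1$. The arguments of $\tilde D$ are positive half-integers or non-positive integers. Each step of the recursion in \eqref{legs} is a non-zero constant times $e^{O(|t|)}$, and at most $E$ steps are needed for each state.

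All these factors are holomorphic and unchanged under $t\mapsto-t$. Hence $\mathcal V_{\phi\psi}(t)=\mathcal V_{\phi\psi}(0)e^{\Xi_{\phi\psi}(t)}$, with $\Xi(-t)=\Xi(t)$ and $\|\Xi(t)\|_{\rm S}\le C$. Since $\|\gamma_0\|=1$, it follows that
\[
\|\mathcal V(t)\|\le C\|\mathcal V(1/N_0)\|\le C/v_{N_0}.
\]

\emph{Step 3: the factor $\Phi$.} Only the Taylor coefficients of $D_{\phi\psi}$ of order below $2\ell$ matter. They are determined by \eqref{logD} and
\begin{equation}\label{part}
\log\frac{D_{\phi\psi}(w)}{D(w)}=2i\sum_{n\ge1}\frac{w^n}n\sum_j\varsigma_j^n\sin(\pi n\kappa_jt),
\end{equation}
so they are holomorphic in $t$. Let $D_0$ be the polynomial $D$ for $N=N_0$, and let $u_n=[w^n]\log(D_{\phi\psi}/D_0)$. Then $u_n$ is a function of $\phi$ plus a function of $\psi$, and $\|u_n\|_{\rm S}\le C\ell^{-2}$ for $n<2\ell$.

The generating function in $\Phi$ is antisymmetric, and multiplying it by $\sum_aw_a^n$ lowers one index by $n$. Therefore
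\[
\mu_{\phi\psi}(t):=\Phi(D_{\phi\psi};O)=\Phi\Big(D_0;\ \exp\Big(\sum_{1\le n\le x<2\ell}u_n\wedge_{x-n}\iota_x\Big)O\Big).
\]
Formula \eqref{product} with $N=N_0$, $\phi=\Omega$ and $\psi=\Omega_-$ has $D_{\phi\psi}=D_0$ and $|\mathcal V_{\phi\psi}|=|D_0(1)|/\sqrt{2N_0}=1$. So the functional $\Phi(D_0;\cdot)$ has norm at most $1/v_{N_0}$. Expanding the exponential gives $\|\mu(t)\|_{\rm S}\le C\|O\|/v_{N_0}$. Together with Step 2, this proves the bound on $F_{\phi\psi}=\mathcal V_{\phi\psi}\mu_{\phi\psi}$.

\emph{Step 4: symmetry.} Assume the additional hypotheses. Since $\gamma_S^*=(-1)^{(q-1)/2}\gamma_S$, we have $\overline{\Phi(f;O)}=\Phi(\bar f;O^*)$, where $\bar f$ has conjugated coefficients. So \eqref{logD} and \eqref{part} give $\overline{\mu_{\phi\psi}(t)}=\mu_{\phi\psi}(-t)$ for real $t$.

On the other hand, $\mu_{\phi\psi}(1/N)$ is the ratio of the $(\phi,\psi)$ entries of $\sum_j\tau_jO$ and $M_0$. Both operators commute with the antiunitary $\Theta$, which fixes $\phi$ and $\psi$ up to phases. So the ratio is real. Hence $\mu(t)=\mu(-t)$ at all small $t=1/N$, and therefore throughout the disc.
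\end{proof}

\section{Proof of Proposition \ref{P3}}

In this section $\nu\to\infty$ and $N=b^j\nu$, where $j\ge0$ is bounded by an arbitrary fixed number. Implied constants may depend on this bound, but exponents and polynomials may not. A \emph{family} $X_N$ of operators or numbers may also depend on $\nu$ and on further parameters. These are held fixed when $N$ varies, and all statements are uniform in them. A family is \emph{moderate} if it is $O(\nu^C)$ for some $C$, and \emph{negligible} if it is $O(\nu^{-p})$ for every $p$.

Let $(\mathsf DX)_N=X_{bN}$. A moderate family on a space independent of $N$ is \emph{admissible} if for every $p$ there is an admissible polynomial $Q$ with $Q(\mathsf D)X=O(\nu^{-p})$. It is \emph{regular} if $Q$ can always be taken of the form $\prod_{i<d}(z-b^{-2i})$.

The condition $Q(\mathsf D)X=O(\nu^{-p})$ says that $X$ is within $O(\nu^{-p})$ of an exact solution of the recurrence. Such a solution is a combination of the functions $N^{-\alpha}\log^rN$, with $r$ less than the multiplicity of $b^{-\alpha}$ and with moderate coefficients independent of $N$. The set $\cE$ is closed under addition, and logarithms occur only with $\alpha\ge\frac{15}4$. Hence admissible families are closed under sums, products, moderate linear maps independent of $N$, and integration over a parameter against a measure of moderate mass. A moderate family that can be approximated to every order by admissible families is admissible. The same holds for regular families.

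\subsubsection*{Locality}

Let $1\le r\le\nu^{1/2}$. A family $X_N$ of operators on the spin space is \emph{$r$-local} if the following holds with an exponent $C$ independent of $r$. For every small $\eta>0$ and all large $\nu$, there is an operator $O$ on at most $r\nu^\eta$ consecutive sites, independent of $N$, such that $\|O\|\le(r\nu^\eta)^C$ and $X_N-\sum_j\tau_jO$ is negligible. In that case
\begin{equation}\label{norm}
\|X_N\|\le r^C\nu^{1+o(1)}.
\end{equation}
If $X$ is even, odd or self-adjoint, we may take $O$ to be so by averaging. Likewise, if $X$ commutes with $\Theta$, we may assume that $\sum_j\tau_jO$ does so for all $N$. Sums and commutators of $r$-local families are $r$-local, and so are their commutators with $H$.

We use the Lieb--Robinson bound for exponentially decaying interactions \cite{NOS} in the following form. Let $O$ act on $\ell$ consecutive sites, and suppose that $d\ge C|s|$ and $\ell+2d<N$. In $e^{isH}Oe^{-isH}$, keep only the terms of $H$ within distance $d$ of these sites. This changes the operator by at most $CN^Ce^{-cd}\|O\|$. The new operator has norm $\|O\|$ and does not depend on $N$. The same holds with $iR$ in place of $H$. In particular $M$ is $1$-local.

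Write $\omega=\ad H$. Call $f$ a \emph{filter} if $f(x)=\int\hat f(s)e^{isx}ds$, where $\int(1+|s|)^p|\hat f(s)|\,ds<\infty$ for all $p$. Then
\begin{equation}\label{filter}
f(\omega/\delta)X=\int\hat f(s)\,e^{isH/\delta}Xe^{-isH/\delta}\,ds .
\end{equation}
The range $|s|>\nu^{\eta/2}$ contributes negligibly. So $f(\omega/\delta)$ preserves $r$-locality if $\delta\ge1/r$ and $\delta$ is independent of $N$.

Fix a smooth real function $\chi$ with $\chi(-x)=\chi(x)$, equal to $1$ on $[-\frac12,\frac12]$ and supported in $[-1,1]$. Then $\chi$, $\chi'$ and $(1-\chi(x))/x$ are filters. For the last one, note that it is square integrable and that all its derivatives are integrable.

\subsubsection*{A unitary flow}

Write the operator \eqref{T} as $e^{-H(h)}$, with Taylor series $H(h)=H+\sum_{n\ge1}h^nV_n$. Differentiating in an eigenbasis of $H(h)$, as in \cite{Has}, gives $H'(h)=-\varphi(\ad H(h))M$, where
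\[
\varphi(x)=\frac x2\coth\frac x2=1+x^2\int e^{isx}\sum_{n\ge1}\frac{e^{-2\pi n|s|}}{2\pi n}\,ds .
\]
Insert the Dyson series for $e^{is\ad H(h)}$. This expresses $V_n$ through commutators and time evolutions of $H,M,V_1,\dots,V_{n-1}$, integrated against exponentially decaying weights. By induction each $V_n$ is $1$-local. Moreover $V_1=-\varphi(\omega)M$.

We now remove all matrix elements with energy transfer above $\delta$, using a version of the similarity renormalization of G{\l}azek and Wilson \cite{GW}. Series in $h$ are formal for the moment.

First take $\delta=1$ and $S=\sum_{n\ge1}h^nS_n$. The coefficient of $h^n$ in $e^SH(h)e^{-S}$ has the form $Y_n(1)-\omega S_n$. Here $Y_n(1)$ is $V_n$ plus nested commutators of $H$ and of the $V_j,S_j$ with $j<n$. Choose $S_n=\omega^{-1}(1-\chi(\omega))Y_n(1)$, so that the coefficient becomes $\chi(\omega)Y_n(1)$.

For $0<\delta\le1$, define recursively in $n$
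\begin{equation}\label{flow}
\begin{aligned}
C_n&=\sum_{j=1}^{n-1}[G_j,W_{n-j}],&\qquad Y_n(\delta)&=Y_n(1)+\int_\delta^1C_n(\delta')\frac{d\delta'}{\delta'},\\
W_n&=\chi(\omega/\delta)Y_n,&G_n&=\frac{1-\chi(\omega/\delta)}\omega\,C_n-\frac1\delta\chi'(\omega/\delta)Y_n .
\end{aligned}
\end{equation}
The operators $C_n,Y_n,W_n$ are self-adjoint, and $S_n,G_n$ are skew-adjoint. With $W=\sum h^nW_n$ and $G=\sum h^nG_n$, we get
\[
-\delta\partial_\delta W=-\omega G+[G,W]=[G,H+W].
\]
So the solution $U=\sum_{n\ge0}h^nU_n$ of $-\delta\partial_\delta U=GU$ with $U(1)=e^S$ satisfies
\begin{equation}\label{conj}
U^*U=1,\qquad UH(h)U^*=H+W .
\end{equation}

The operators in \eqref{flow} are rotation invariant, and they are even or odd according to the parity of $n$. They are $r$-local if $\delta\ge1/r$ is independent of $N$. The matrix elements of $W_n$, $C_n$ and $G_n$ vanish when the energy transfer exceeds $n\delta$.

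Let $X^\circ=X-\langle\Omega,X\Omega\rangle$. For a cutoff $\Lambda$, we evaluate the flow at $\delta=\Lambda/N$ and rescale:
\[
\tilde Y_n(\Lambda)=N^{1-\frac{15n}8}Y_n^\circ,\quad\tilde W_n(\Lambda)=N^{1-\frac{15n}8}W_n^\circ,\quad\tilde C_n(\Lambda)=N^{1-\frac{15n}8}C_n^\circ,\quad\tilde G_n(\Lambda)=N^{-\frac{15n}8}G_n .
\]
The next lemma is the main step. Its proof compares varying $N$ at fixed $\Lambda$ with varying $N$ at fixed $\delta$.

\begin{lemma}\label{key}
Fix $n\ge1$, $A\ge1$ and $0<\epsilon<\frac1{20}$. For $\nu^{3/4}\le\Lambda\le\nu^{1-\epsilon}$ and $1\le E\le A\Lambda$, the compressions to $\cF_E$ of $\tilde Y_n(\Lambda)$, $\tilde W_n(\Lambda)$, $\tilde C_n(\Lambda)$ and $\tilde G_n(\Lambda)$ are admissible. For $n=1$ they are regular.
\end{lemma}

\begin{proof}
The families are moderate by \eqref{norm}. We use induction on $n$, for all $A$ and $\epsilon$ simultaneously.

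\emph{Filters.} By Lemma \ref{vac} and the Taylor series of $\varepsilon(\theta)$, the diagonal operator $NH|_E$ is a polynomial in $N^{-2}$ of degree below $d$, up to $O(E(E/N)^{2d})$. So it is regular, and with $H_\infty$ independent of $N$,
\begin{equation}\label{Hinf}
|NH-H_\infty|\le C(\text{level}+1)^3N^{-2}.
\end{equation}
In particular $(NH-H_\infty)/\Lambda=O(\nu^{-2\epsilon})$ on $\cF_E$. Take $\delta=\Lambda/N$ in \eqref{filter} and expand the exponentials in powers of this operator. It follows that $f(N\omega/\Lambda)$ preserves admissibility and regularity for every filter $f$. By \eqref{flow}, $\tilde W_n$ and $\Lambda\tilde G_n$ are obtained from $\tilde Y_n$ and $\tilde C_n$ by such maps. So it suffices to treat $\tilde Y_n$ and $\tilde C_n$.

\emph{The case $n=1$.} Here $C_1=0$ and $Y_1=-\varphi(\omega)M$. The family $M$ is $1$-local, odd and self-adjoint, and it commutes with $\Theta$. By Proposition \ref{P2}(b), up to a negligible error,
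\begin{equation}\label{M}
N^{-7/8}M|_E=N^{1/8}v_NF(1/N),\qquad F(-t)=F(t),
\end{equation}
where $F$ is moderate on a disc of radius at least $\nu^{-1+\epsilon/2}$. By Cauchy's estimates and Lemma \ref{vac}, this family is regular. On $\cF_E$, the map $\varphi(\omega)$ is a power series in $\omega^2=N^{-2}(\ad NH)^2=O(\nu^{-2\epsilon})$. So $\tilde Y_1|_E$ is regular.

\emph{The case $n\ge2$.} Up to a scalar, $\tilde C_n$ equals $\sum_j[\tilde G_j,\tilde W_{n-j}]$. By \eqref{level} and the bound on energy transfer, the intermediate states in these products lie in $\cF_{A'\Lambda}$ for a constant $A'$. Since $\Omega\in\cF_E$, subtracting the vacuum expectation is a bounded linear map on compressions. So by induction $\tilde C_n(\Lambda)|_E$ is admissible, and it is regular if $n=2$. This holds for all $A$ and $\epsilon$.

Let $\Lambda_1=\nu^{1-\epsilon/4}$. We have
\[
\tilde Y_n(\Lambda)=\tilde Y_n(\Lambda_1)+\int_\Lambda^{\Lambda_1}\tilde C_n(\Lambda')\frac{d\Lambda'}{\Lambda'},
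\]
and the compression of the integral is admissible. For bounded $i,j\ge0$, let $y(j,i)$ be $\tilde Y_n(b^i\Lambda_1)|_E$ at $N=b^j\nu$. Then $\mathsf D$ is the shift in $j$. Let $\mathsf S$ be the shift in $i$, and fix $p$.

The difference $(1-\mathsf S)y$ is the integral of $\tilde C_n|_E$ over $[b^i\Lambda_1,b^{i+1}\Lambda_1]$. By what we just proved, with $\epsilon/5$ in place of $\epsilon$, there is an admissible polynomial $Q_1$ such that
\begin{equation}\label{IR}
Q_1(\mathsf D)(1-\mathsf S)y=O(\nu^{-p}).
\end{equation}
If $n=2$, its roots are distinct numbers of the form $b^{-2k}$.

The shift $\mathsf{DS}$ changes $N$ but keeps $\delta=b^{i-j}\nu^{-\epsilon/4}$ fixed. For fixed $\delta$ of this size, $Y_n(\delta)$ is $\nu^{\epsilon/3}$-local. So Proposition \ref{P2} applies with $\ell\le\nu^{2\epsilon/5}$, and $E\ell^2/N=O(\nu^{-\epsilon/5})$. By Taylor expansion and Lemma \ref{vac}, $N^{1-15n/8}Y_n^\circ(\delta)|_E$ is, to every order, a combination of finitely many powers $N^{-\alpha_n-k}$ with $k\in\N_0$. Here
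\[
\alpha_n=\tfrac{15}8n-1\quad(n\text{ even}),\qquad\alpha_n=\tfrac{15}8(n-1)\quad(n\text{ odd}).
\]
For even $n$ we used that the scalar $F(0)$ cancels in $Y_n^\circ$. Hence
\begin{equation}\label{UV}
Q_2(\mathsf{DS})y=O(\nu^{-p}),\qquad Q_2(z)=\prod_{k<d}(z-b^{-\alpha_n-k}),
\end{equation}
for some $d$. The exponents $\alpha_n+k$ belong to $\frac{11}4+\N_0+\frac{15}4\N_0\subset\cE$. Also $\alpha_2=\frac{11}4$, and $\alpha_n\ge\frac{15}4$ for $n\ge3$. In both cases $Q_1Q_2$ is admissible.

The polynomial $Q_2(\mathsf D)-Q_2(\mathsf{DS})$ is divisible by $1-\mathsf S$. So \eqref{IR} and \eqref{UV} give $Q_1(\mathsf D)Q_2(\mathsf D)y=O(\nu^{-p})$. Thus $\tilde Y_n(\Lambda_1)|_E$ is admissible, which completes the induction.
\end{proof}

It remains to pass from these operators to eigenvalues.

\begin{proof}[Proof of Proposition \ref{P3}]
Let $g=L^{15/8}=\nu^{o(1)}$ and $h=gN^{-15/8}$. Fix an integer $K\ge2p+4$. By \eqref{norm} we can choose $\epsilon<\frac1{20}$, depending only on $K$, such that for $\Lambda=\nu^{1-\epsilon}$ and $\delta=\Lambda/N$,
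\[
\|W_n\|\le\nu^{1.01},\qquad\|U_n\|\le\nu^{1.01n}\qquad(1\le n\le K).
\]
Put $\mathcal W=\sum_{n\le K}g^n\tilde W_n(\Lambda)$. Then $\|\mathcal W\|\le\nu^{0.14}$, and the terms with $n\ge2$ are $O(\nu^{-1})$. We work on rotation invariant vectors.

\emph{Step 1: truncating the series.} Truncate $U$, $U^*$ and $W$ at order $K$. For complex $z$, consider
\[
U^*(z)U(z)-1\qquad\text{and}\qquad U(z)e^{zM/2}e^{-H}e^{zM/2}U^*(z)-e^{-H-W(z)}.
\]
These entire functions vanish to order $K+1$ at $z=0$ by \eqref{conj}. Since $H\ge0$, they are bounded by a constant for $|z|\le\nu^{-9/8}$. As $h\nu^{9/8}\le\nu^{-1/2}$, both are $O(\nu^{-K/2})$ at $z=h$. So the ordered eigenvalues of \eqref{T} and of $e^{-H-W(h)}$ agree up to $O(\nu^{-K/2})$.

The three lowest eigenvalues of $NH+\mathcal W$ are $O(\nu^{0.14})$. Taking logarithms, we see that they equal $-N\log\lambda_i$, $i=0,1,2$, up to a common shift and an error $O(\nu^{1-K/2})$.

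\emph{Step 2: truncating the space.} Let $\psi$ be a unit eigenvector for one of these eigenvalues $\kappa$, and let $\mathsf Q_j$ be the projection onto $NH>j\Lambda$. By the bound on energy transfer,
\[
(NH-\kappa)\mathsf Q_{j+1}\psi=-\mathsf Q_{j+1}\mathcal W\mathsf Q_j\psi,\qquad\text{so}\qquad\|\mathsf Q_{j+1}\psi\|\le\nu^{-1/2}\|\mathsf Q_j\psi\| .
\]
Let $E=K\Lambda$. By \eqref{level}, $\psi$ is within $\nu^{-K/2}$ of $\cF_E$. Let $\kappa_0(N)\le\kappa_1(N)\le\kappa_2(N)$ be the lowest eigenvalues of $\mathcal K_N=(NH+\mathcal W)|_E$. The min-max principle gives
\begin{equation}\label{eig}
\kappa_{i+1}(N)-\kappa_i(N)=N\log(\lambda_i/\lambda_{i+1})+O(\nu^{1-K/2})\qquad(i=0,1).
\end{equation}
By Lemma \ref{key}, the family $\mathcal K_N$ is admissible.

\emph{Step 3: perturbation theory in $N$.} We have $L^{4/5}=o(\log\nu)$. So by Proposition \ref{P1}(b) and \eqref{q2}, both gaps in \eqref{eig} are at least $\nu^{-o(1)}$. Let $\rho=\nu^{-\epsilon/2}$, and let $z$ lie on the circle of radius $\rho$ around $\kappa_i(\nu)$, for $i=0$ or $1$. Then $\mathcal R=(\mathcal K_\nu-z)^{-1}$ has norm $1/\rho$.

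Let $\mathsf Q$ be the projection onto the levels above $\nu^{1/2}$. Let $\mathsf w$ be the diagonal operator equal to $\nu H$ (at $N=\nu$) on these levels, and equal to $1$ on the others. Then
\[
\mathsf Q\mathcal R=\mathsf Q\mathsf w^{-1}\big(1+(z-\mathcal W|_E)\mathcal R\big),\qquad\|\mathsf Q\mathsf w^{-1/2}\|\le\nu^{-1/4}.
\]
This gives first $\|\mathsf w^{1/2}\mathsf Q\mathcal R\|\le C\nu^{-0.11}/\rho\le1$, and likewise at $\bar z$. It then gives $\|\mathsf w^{1/2}\mathsf Q\mathcal R\mathsf Q\mathsf w^{1/2}\|\le2$. Hence
\begin{equation}\label{res}
\|\mathsf w^{1/2}\mathcal R\mathsf w^{1/2}\|\le C/\rho .
\end{equation}

We claim that $\Delta_N=\mathcal K_N-\mathcal K_\nu$ satisfies
\begin{equation}\label{small}
\|\mathsf w^{-1/2}\Delta_N\mathsf w^{-1/2}\|\le C\nu^{-2\epsilon}.
\end{equation}
For the part coming from $NH$, this follows from \eqref{Hinf} and \eqref{level}. The blocks of $\mathcal W$ that involve $\mathsf Q$ contribute $O(\nu^{0.14-1/4})$. In the remaining block, the terms with $n\ge2$ are $O(\nu^{-1})$. Moreover $\chi(\omega/\delta)=1$ and $\varphi(\omega)=1+O(\nu^{-1})$ there. Apply \eqref{M} with $\nu^{1/2}$ in place of $E$. By Proposition \ref{P2}(b), we may take $F$ bounded by $\nu^{0.15}$ on a disc of radius $\nu^{-0.55}$. Since $F(-t)=F(t)$, this block of $\tilde W_1$ varies with $N$ by $O(\nu^{-3/4})$. This proves \eqref{small}.

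By \eqref{res} and \eqref{small}, the Neumann series for $(\mathcal K_\nu+s\Delta_N-z)^{-1}$ converges with ratio at most $\nu^{-\epsilon}$, for all $s\in[0,1]$. So no eigenvalue crosses the circle as $s$ varies, and the circle encloses exactly one eigenvalue of $\mathcal K_N$, namely $\kappa_i(N)$. Let $\psi_i$ be the unit eigenvector of $\mathcal K_\nu$ for $\kappa_i(\nu)$. Then
\[
\kappa_i(N)=\frac{I_1}{I_0},\qquad I_k=\frac1{2\pi\mathrm i}\oint z^k\,\langle\psi_i,(z-\mathcal K_N)^{-1}\psi_i\rangle\,dz .
\]
The Neumann series shows that $I_0=1+O(\nu^{-\epsilon})$. Its terms are products of $\Delta_N$ and of moderate operators independent of $N$, so $I_0$ and $I_1$ are admissible. Expanding $1/I_0$ as a geometric series shows that $\kappa_i(N)$ is admissible.

Hence $Q(\mathsf D)(\kappa_1-\kappa_0)=O(\nu^{-p})$ for some admissible polynomial $Q$. By \eqref{eig} and the choice of $K$, the same holds for $Nm_N(gN^{-15/8})$.
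\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Ons} L.~Onsager. Crystal statistics I. \emph{Phys. Rev.} 65 (1944).
\bibitem{CJN} F.~Camia, J.~Jiang, C.~M.~Newman. Exponential decay for the near-critical scaling limit of the planar Ising model. \emph{Comm. Pure Appl. Math.} 73 (2020).
\bibitem{KR} F.~R.~Klausen, A.~Raoufi. Mass scaling of the near-critical 2D Ising model using random currents. arXiv:2105.13673.
\bibitem{JK1} J.~Jiang, F.~R.~Klausen. A simple proof of exponential decay for the near-critical planar Ising model. arXiv:2512.07554.
\bibitem{Ott} S.~Ott. Sharp asymptotics for the truncated two-point function of the Ising model with a positive field. \emph{Comm. Math. Phys.} 374 (2020).
\bibitem{JK2} J.~Jiang, F.~R.~Klausen. An upper gap for the near-critical planar Ising model. arXiv:2612.28882.
\bibitem{Pan} R.~Panis. Mass scaling of the near-critical Ising model in dimensions $d\ge4$. arXiv:2608.24868.
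\bibitem{Weg} F.~J.~Wegner. Corrections to scaling laws. \emph{Phys. Rev. B} 5 (1972).
\bibitem{AF} A.~Aharony, M.~E.~Fisher. Nonlinear scaling fields and corrections to scaling near criticality. \emph{Phys. Rev. B} 27 (1983).
\bibitem{CH} M.~Caselle, M.~Hasenbusch. Critical amplitudes and mass spectrum of the 2D Ising model in a magnetic field. \emph{Nucl. Phys. B} 579 (2000).
\bibitem{Zam} A.~B.~Zamolodchikov. Integrals of motion and S-matrix of the (scaled) $T=T_c$ Ising model with magnetic field. \emph{Int. J. Mod. Phys. A} 4 (1989).
\bibitem{Fat} V.~A.~Fateev. The exact relations between the coupling constants and the masses of particles for the integrable perturbed conformal field theories. \emph{Phys. Lett. B} 324 (1994).
\bibitem{CMR} L.~Chayes, J.~Machta, O.~Redner. Graphical representations for Ising systems in external fields. \emph{J. Stat. Phys.} 93 (1998).
\bibitem{AHP} M.~Aizenman, M.~Harel, R.~Peled. Exponential decay of correlations in the 2D random field Ising model. \emph{J. Stat. Phys.} 180 (2020).
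\bibitem{DHX} J.~Ding, F.~Huang, A.~Xia. A phase transition and critical phenomenon for the two-dimensional random field Ising model. arXiv:2310.12141.
\bibitem{SML} T.~D.~Schultz, D.~C.~Mattis, E.~H.~Lieb. Two-dimensional Ising model as a soluble problem of many fermions. \emph{Rev. Mod. Phys.} 36 (1964).
\bibitem{BB} R.~Balian, E.~Br\'ezin. Nonunitary Bogoliubov transformations and extension of Wick's theorem. \emph{Nuovo Cimento B} 64 (1969).
\bibitem{Lus} M.~L\"uscher. Volume dependence of the energy spectrum in massive quantum field theories I. \emph{Comm. Math. Phys.} 104 (1986).
\bibitem{EN} S.~P.~Eveson, R.~D.~Nussbaum. Applications of the Birkhoff--Hopf theorem to the spectral theory of positive linear operators. \emph{Math. Proc. Cambridge Philos. Soc.} 117 (1995).
\bibitem{BL} A.~I.~Bugrij, O.~Lisovyy. Spin matrix elements in 2D Ising model on the finite lattice. \emph{Phys. Lett. A} 319 (2003).
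\bibitem{IL} N.~Iorgov, O.~Lisovyy. Ising correlations and elliptic determinants. \emph{J. Stat. Phys.} 143 (2011).
\bibitem{Liu} Y.~Liu. Spin-operator form factors of the critical Ising chain and their finite volume scaling limits. arXiv:2601.00751.
\bibitem{GHP} R.~Gheissari, C.~Hongler, S.~C.~Park. Ising model: local spin correlations and conformal invariance. \emph{Comm. Math. Phys.} 367 (2019).
\bibitem{Ste} J.~R.~Stembridge. Nonintersecting paths, Pfaffians, and plane partitions. \emph{Adv. Math.} 83 (1990).
\bibitem{NOS} B.~Nachtergaele, Y.~Ogata, R.~Sims. Propagation of correlations in quantum lattice systems. \emph{J. Stat. Phys.} 124 (2006).
\bibitem{Has} M.~B.~Hastings. Quantum belief propagation: an algorithm for thermal quantum systems. \emph{Phys. Rev. B} 76 (2007).
\bibitem{GW} S.~D.~G{\l}azek, K.~G.~Wilson. Renormalization of Hamiltonians. \emph{Phys. Rev. D} 48 (1993).
\end{thebibliography}

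\end{document}
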